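\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{remk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hL}{\widehat{L}}

\begin{document}

\title{Lagrangian concordance does not imply Hamiltonian isotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two closed exact Lagrangians joined by an embedded exact Lagrangian cylinder need not be Hamiltonian isotopic, even when they are spheres. Let $L$ be any closed connected manifold of dimension at least seven and even Euler characteristic. After attaching a $1$-handle and a $2$-handle to $T^*L$, we find infinitely many exact Lagrangian copies of $L$, no two of which are Hamiltonian isotopic. Any two of them are joined by an exact Lagrangian cobordism diffeomorphic to $\R\times L$, are smoothly isotopic, and have Legendrian isotopic lifts. Thus the conjecture of Biran and Cornea that exact cobordisms are suspensions fails even for simply connected cylinders.

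The examples are built from the smooth pseudo-isotopies of Hatcher and Wagoner. We distinguish them by a linking invariant defined with generating functions on a circle bundle, which detect the second homotopy group of the ambient manifold. An index formula shows that the indeterminacy of this invariant is divisible by the Euler characteristic of $L$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lagrangian cobordisms go back to Arnold \cite{Arn80}. Their present importance comes from the discovery by Biran and Cornea \cite{BC13,BC14} that exact and monotone cobordisms in $\C\times M$ produce relations in the Fukaya category of $M$. A cobordism with many ends gives a cone decomposition, and a cobordism with two ends gives an isomorphism. This correspondence respects finer structures as well. Campling \cite{Cam19}, for instance, constructed a duality on the Fukaya category of cobordisms which is compatible with the weak Calabi-Yau structure on the Fukaya category of $M$.

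One would like to know how much geometry a cobordism retains beyond this algebra. The basic exact cobordisms with two ends are the suspensions of Hamiltonian isotopies. In 2012 Biran and Cornea conjectured that, up to Hamiltonian isotopy, there are no others (see \cite[\S 1]{Sua17}). The evidence has been topological. Su\'arez \cite{Sua17} and Barraud and Su\'arez \cite{BS19} showed that in high dimensions, under hypotheses on spin structures, Maslov classes and fundamental groups, an exact cobordism is diffeomorphic to a cylinder. Their hypothesis on fundamental groups is automatic when the ends are simply connected. We call a cobordism which is a cylinder a \emph{concordance}. The remaining content of the conjecture then resembles the theorem of Cerf \cite{Cer70} that pseudo-isotopy implies isotopy for simply connected manifolds: does Lagrangian concordance imply Hamiltonian isotopy?

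In this paper we show that it does not. Our main result (Theorem \ref{THM: main}) applies to every closed connected manifold $L$ of dimension $n\ge7$ with even Euler characteristic, and in particular to $S^n$. It gives a Weinstein manifold $M$, obtained from $T^*L$ by attaching two subcritical handles, which contains infinitely many Hamiltonian isotopy classes of exact Lagrangian copies of $L$ within a single concordance class. These Lagrangians are also smoothly isotopic, and their lifts to $M\times\R$ are Legendrian isotopic.

\subsection{Context and new ingredients}

Most known ways to tell Lagrangians apart cannot succeed here. The knotted spheres of Seidel \cite{Sei99} are distinguished by Floer homology, which is a cobordism invariant. The higher torsion of \'Alvarez-Gavela, Igusa and Sullivan \cite{AIS26} is an invariant of Legendrian isotopy. The recent counterexample to the nearby Lagrangian conjecture \cite{Ope26} is not Hamiltonian isotopic to the zero section, but we do not know of a cobordism between the two. Embedded cobordisms between non-isotopic Lagrangians have been constructed by surgery \cite{BC13,Hau20}, but those examples are not exact cylinders. To the best of our knowledge, no counterexample to the conjecture of Biran and Cornea has appeared in the literature.

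The construction is local. We push a finger of $L$ around a handle until it returns parallel to $L$. The two parallel sheets are the zero section and the graph of $ds$, where $s$ is a coordinate. We then replace $s$ by another function without critical points, corresponding to one of the non-trivial pseudo-isotopies of $S^1\times D^{n-2}$ found by Hatcher and Wagoner \cite{HW73}. The two functions are joined by a function without critical points in one more variable, and this gives the concordance.

The work lies in showing that no Hamiltonian isotopy undoes this operation. The idea of detecting pseudo-isotopies by generating functions is due to Eliashberg and Gromov \cite{EG98}, who studied Lagrangians in the complement of a fixed zero section. Passing to a cyclic cover of $M$ gives us two disjoint Lagrangians to which we can hope to apply it. There are, however, two obstacles.

First, the pseudo-isotopies we use die in any simply connected manifold, so a generating function over a sphere cannot see them. They survive in the space of paths between the two Lagrangians, whose fundamental group comes from $\pi_2(M)$. To retain this group we embed the cover in a larger cotangent bundle and use generating functions defined on a Hopf bundle. Embeddings of positive codimension were used for a related purpose by Nadler and Shende \cite{NS20}; see also \cite{Fre26} for generating functions in Liouville manifolds.

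Second, a hypothetical isotopy may travel through all of $M$, and loops of Lagrangians can carry pseudo-isotopy classes of their own. We show that their contribution is a multiple of $\chi(L)$. The method, which is to add a large multiple of a Morse function on $L$, follows the study of Whitehead torsion for nearby Lagrangians by Abouzaid and Kragh \cite{AK18} and by Courte and Porcelli \cite{CP25}. The latter also found divisibility by the Euler characteristic in their setting. The Hatcher-Wagoner classes have order two, so the contribution vanishes when $\chi(L)$ is even.

\subsection{Organization of the paper}
Section \ref{SEC: top} reviews pseudo-isotopies and proves the index formula. Section \ref{SEC: geom} collects what we need about cobordisms and generating functions. In Section \ref{SEC: construction} we construct $M$ and the knotted Lagrangians and state the main theorem, which is proved in Section \ref{SEC: proof}. The last section discusses the cases left open.

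\section{Topological preliminaries}\label{SEC: top}

In this section we set up an invariant which compares two functions without critical points, and we compute it in two situations.

\subsection{Pseudo-isotopies}

Let $Z$ be a compact manifold. A \textbf{pseudo-isotopy} of $Z$ is a diffeomorphism of $Z\times[0,1]$ which is the identity on $Z\times\{0\}\cup\partial Z\times[0,1]$. Let $\mathcal{E}(Z)$ be the space of functions on $Z\times[0,1]$ which have no critical points and agree with the projection $\xi$ to $[0,1]$ near the boundary. Composition with $\xi$ identifies the group of isotopy classes of pseudo-isotopies with $\pi_0\mathcal{E}(Z)$, where the group law is given by stacking functions (see \cite{Cer70} or \cite[\S 1.1]{Igu21}).

There are two \textbf{suspension} maps $\pi_0\mathcal{E}(Z)\to\pi_0\mathcal{E}(Z\times[-1,1])$. They take $\xi+h$ to
\[
\xi\pm\eta^2+\kappa(\eta)h,
\]
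where $\kappa$ is a slowly varying cutoff function equal to $1$ near $\eta=0$, and $\xi\pm\eta^2$ is used as the new height coordinate. Write $P(Z)$ for the colimit of the groups $\pi_0\mathcal{E}(Z\times[-1,1]^k)$ under either one. We use the following classical results.

\begin{thm}[\cite{HW73,Hat78,Igu84,Igu88}]\label{THM: HW}\leavevmode
\begin{enumerate}
\item $P$ is a homotopy functor to abelian groups. An embedding of codimension zero induces extension by the identity, and the projection $Z\times[-1,1]\to Z$ induces the inverse of suspension. The two suspensions of a class differ by a sign.
\item Set $\A=P(S^1)$. There is a surjection $\bigoplus_{k\in\Z\setminus\{0\}}\Z_2\,a_k\to\A$ with finite kernel. A self-map of $S^1$ of degree $d\neq0$ takes $a_k$ to $a_{dk}$.
\item For $m\ge6$, the map $\pi_0\mathcal{E}(S^1\times D^{m-1})\to\A$ is surjective.
\end{enumerate}
\end{thm}

Parts (2) and (3) are the case $Z\simeq S^1$ of the exact sequence
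\[
K_3(\Z[\pi_1Z])\to Wh_1^+(\pi_1Z;\Z_2\oplus\pi_2Z)\to P(Z)\to Wh_2(\pi_1Z)\to0,
\]
and of the realization of its second term in dimensions at least six; both are reviewed in \cite{Igu21}. Here one uses that $Wh_2(\Z)=0$ and that $K_3(\Z[t^{\pm1}])$ is finite. Note that $\A$ is infinite and $2\A=0$.

\subsection{The invariant $\Theta$}

Let $V$ be a manifold without boundary and fix a map $c:V\to S^1$. A function $g:V\to\R$ is \textbf{regular} if there is a complete vector field $v$ with $dg(v)=1$. The flow of $v$ identifies $V$ with $g^{-1}(0)\times\R$. A \textbf{box} for $g$ is a compact submanifold $Z\times[a,b]\subset V$ of codimension zero on which $g$ is the projection. Every compact set lies in the interior of a box.

\begin{defn}
Let $g$ be regular, and let $g'$ be a function without critical points which equals $g$ outside a compact set. Choose a box $Z\times[a,b]$ containing this set in its interior. Then $\Theta(g',g)\in\A$ is the image of the class of $g'$ under
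\[
\pi_0\mathcal{E}(Z)\to P(Z)\xrightarrow{c_*}\A.
\]
\end{defn}

The choice of box does not matter. Indeed, the vertical vector fields of two boxes extend to complete fields as above which agree outside a compact set. Linear interpolation between them gives a path of product structures on $V$, and enlarging a box within one product structure has no effect by Theorem \ref{THM: HW}(1). In the same way, $\Theta(g'_t,g_t)$ is constant for a smooth family of pairs, provided the differences have support in a fixed compact set and the $g_t$ admit a smooth family of complete fields. We call this \textbf{homotopy invariance}.

A partition of unity shows that $g'$ is again regular. If $g''$ is a third such function, then
\begin{equation}\label{EQ: cocycle}
\Theta(g'',g)=\Theta(g'',g')+\Theta(g',g).
\end{equation}
To see this, write $g'=g\circ F$ on a large box, where $F$ is a pseudo-isotopy. Then $g''=g\circ G\circ F$, where $G$ represents $\Theta(g'',g')$.

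Now let $Z$ be any manifold without boundary. A compactly supported function $h$ on $Z\times\R$ is \textbf{admissible} if $\xi+h$ has no critical points, and we then write $\Theta(h)=\Theta(\xi+h,\xi)$. The rescaled functions
\begin{equation}\label{EQ: rescale}
h_\mu(z,\xi)=\mu\,h(z,\xi/\mu),\qquad 0<\mu\le1,
\end{equation}
are admissible and have the same invariant.

\begin{lem}\label{LEM: local}
Let $g$ be regular on $V$. Suppose that $V$ contains an open subset $Z\times J\times D$, where $J$ is an interval and $D\subset\R^N$ is a ball about $0$, on which $g=\xi+Q(\eta)+\mathrm{const}$ for a non-degenerate quadratic form $Q$. Let $h$ be admissible with support in $Z\times J$. Let $\kappa:D\to[0,1]$ be compactly supported and equal to $1$ near $0$, with
\begin{equation}\label{EQ: domination}
|d\kappa|\cdot\sup|h|<|dQ|\quad\text{on }D\setminus\{0\}.
\end{equation}
Then $g+\kappa h$ has no critical points, and $\Theta(g+\kappa h,g)=\Theta(h)$. The right-hand side is computed using the restriction of $c$ to $\{\eta=0\}$.
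\end{lem}

\begin{proof}
By \eqref{EQ: domination}, the $\eta$-derivative of $g+\kappa h$ vanishes only at $\eta=0$, and there the function is $\xi+h$ up to a constant. This proves the first claim.

We may assume $0\in J$. Replacing $h$ by $h_\mu$ and $\kappa$ by $\kappa(\eta/\sqrt\mu)$ preserves \eqref{EQ: domination}, and so preserves the invariant. For small $\mu$ the support of the perturbation lies in a box
\[
\{z\in Z_0,\ |\eta|\le C\sqrt\mu,\ |\xi+Q(\eta)|\le C'\mu\}\subset Z\times J\times D.
\]
In this box the function is an iterated suspension of $\xi+h_\mu$. Here the choice of cutoff is irrelevant, because \eqref{EQ: domination} is a convex condition. The invariant is therefore $\pm\Theta(h)=\Theta(h)$.
\end{proof}

\subsection{An index formula}

\begin{prop}\label{PROP: index}
Let $L$ be a closed manifold and let $h$ be a compactly supported function on $L\times Z\times\R$, with restriction $h_q$ to the fibre over $q\in L$. Let $f$ be a Morse function on $L$ whose critical points lie in a connected open set $\Omega$. Suppose that
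\begin{enumerate}
\item $h_q$ is admissible for all $q\in\Omega$,
\item $\xi+h+Rf$ has no critical points for any $R\ge0$.
\end{enumerate}
Then $\Theta(h)=\chi(L)\,\Theta(h_q)$ for $q\in\Omega$.
\end{prop}

\begin{proof}
By homotopy invariance, $\Theta(h)=\Theta(\xi+h+Rf,\xi+Rf)$ for all $R\ge0$. Choose disjoint Morse charts around the critical points $q_1,\ldots,q_k$ of $f$, and cutoff functions $\kappa_i$ supported in these charts and equal to $1$ near $q_i$. Consider
\[
\xi+Rf+(1-t)h+t\sum_i\kappa_ih_{q_i},\qquad t\in[0,1].
\]
Over a small neighbourhood of $q_i$, independent of $R$, the restriction of this function to each fibre is $C^1$-close to $\xi+h_{q_i}$ up to a constant. It therefore has no critical points. Outside these neighbourhoods the term $R\,df$ dominates the derivative along $L$ once $R$ is large. So we may replace $h$ by $\sum\kappa_ih_{q_i}$.

We now add the terms $\kappa_ih_{q_i}$ one at a time. For large $R$, Lemma \ref{LEM: local} and \eqref{EQ: cocycle} give $\Theta(h)=\sum_i\Theta(h_{q_i})$. The summands are equal because $\Omega$ is connected, and $k\equiv\chi(L)$ modulo $2$.
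\end{proof}

\section{Geometric preliminaries}\label{SEC: geom}

\subsection{Lagrangian cobordisms}

Let $(M,\lambda)$ be a Liouville manifold. A \textbf{Lagrangian cobordism} between closed Lagrangians $L',L''\subset M$ is an embedded Lagrangian $W\subset T^*\R\times M$ which, outside a compact subset, is the union of $(-\infty,-\tau_0]\times L'$ and $[\tau_0,\infty)\times L''$. Here $\R\subset T^*\R=\C$ is the zero section. We call $W$ a \textbf{concordance} if it is diffeomorphic to $\R\times L'$. A concordance between exact Lagrangians is exact, since it retracts to either end.

Concordances can be reversed and concatenated, and a Hamiltonian isotopy gives a concordance by suspension \cite{BC13}. A Hamiltonian isotopy of a cobordism is required to preserve its ends. So a cobordism whose ends are not Hamiltonian isotopic in $M$ is not Hamiltonian isotopic to a suspension.

A connected exact Lagrangian has a \textbf{Legendrian lift} to $M\times\R$, unique up to translation, given by a primitive of $\lambda$. The lift of an exact immersion is embedded if the primitive takes different values on the two sheets at each double point.

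\subsection{Generating functions on a circle bundle}

Let $E\to X$ be a principal circle bundle over a closed manifold. A function $S:E\times\R^N\to\R$ \textbf{generates} an immersed Lagrangian $K\to T^*X$ if its derivative along the fibres of $E\times\R^N\to X$ vanishes transversely, and the differential of $S$ identifies this zero locus with $K$. Projecting the zero locus to $E$ then gives a section of the pullback of $E$ to $K$.

We call $S$ \textbf{tame} if it equals the first coordinate $\xi$ of $\R^N$ outside a compact set and if, viewed as a function over the base $E$, it generates an embedded Legendrian in $J^1E$.

\begin{prop}\label{PROP: lifting}
Let $S$ be a tame function generating $K$, and let $\psi_t$ be a compactly supported Hamiltonian isotopy of $T^*X$. Then there is a smooth family of functions $S_t$ generating $\psi_t(K)$, such that $S_0=S\oplus Q$ for a non-degenerate quadratic form $Q$ and $S_t=S_0$ outside a fixed compact set.
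\end{prop}

\begin{proof}
A connection gives a projection $T^*E\to T^*X$, by which we pull back the Hamiltonian. The result is invariant under the circle. Its flow therefore preserves the hypersurface of covectors vanishing on the fibres, and covers $\psi_t$ there. The flow lifts to a Legendrian isotopy in $J^1E$.

We apply Chekanov's theorem \cite{Che96} in the form given in \cite[\S 3]{ST13}. It states that a generating function which is linear at infinity extends along any Legendrian isotopy, after stabilization by a quadratic form, to a smooth family which is constant outside a compact set. Viewed over $X$, the resulting functions generate the symplectic reductions along the above hypersurface, which are the $\psi_t(K)$.
\end{proof}

We write points of $T^*\R^3=\C^3$ as $w=(x,y)$ and set $\ell_0=\{y=x\}$ and $\ell_1=\{y=-x\}$.

\begin{lem}\label{LEM: saucer}
Let $U\subset\R^3$ be an open ball with centre $b$, let $I$ be a line through $b$, and let $i\in\{0,1\}$. There is a tame function $F$ on $(U\times S^1)\times\R$ generating an immersed sphere $\Lambda\to T^*U$ with the following properties. The sphere contains a neighbourhood of $(b,0)$ in $(b,0)+\ell_i$, and no other point of it maps to $I\times\{0\}$.
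\end{lem}

\begin{proof}
Start with the standard generating function, equal to $\xi$ outside a compact set, for a Legendrian unknot over a small $4$-ball. Near its fibrewise critical locus it is
\[
\xi^3/3-(\delta-|x-b'|^2-\varphi^2)\,\xi,
\]
where $\varphi$ is the coordinate on $S^1$ and $0<|b'-b|^2<\delta$. Add a compactly supported function on $U\times S^1$ which equals $g(x)+C\varphi^2$ over the $4$-ball. A fibrewise translation of $\xi$ makes the sum equal to $\xi$ at infinity.

On the fibrewise critical locus the $\varphi$-derivative is $2\varphi(\xi+C)$. For large $C$ it vanishes transversely, exactly at $\varphi=0$. Thus $\Lambda$ is a Whitney sphere translated by $dg$. Choose $g$ near $b$ so that one sheet is the required disc. The other sheet misses $(b,0)$ since $b\ne b'$. Choose $g$ generically elsewhere, so that the rest of this $3$-manifold misses the line $I\times\{0\}\subset\R^6$.
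\end{proof}

\section{The Weinstein manifold $M$ and its knotted Lagrangians}\label{SEC: construction}

From now on $L$ is a closed connected manifold of dimension $n\ge7$.

\subsection{The manifold $M$}\label{SUBSEC: M}

Inside a ball in $L$, choose a chart
\[
S^1\times D^{n-2}(2)\times[-2,2],
\]
with coordinates $(\theta,z,s)$ and dual coordinates $(p_\theta,p_z,\sigma)$. Fix a metric on $L$ which is the flat product metric in this chart, and write $D_r^*L$ for the codisc bundle of radius $r$.

Let $\gamma$ be the arc in the $(s,\sigma)$-plane with successive vertices $(-1,0)$, $(-1,4)$, $(1,4)$, $(1,0)$, with its two corners slightly rounded. Then
\[
\Gamma=\{p_\theta=0,\ z=p_z=0,\ (s,\sigma)\in\gamma\}\subset T^*L
\]
is an isotropic annulus. It leaves $D_1^*L$ in the Liouville direction along two isotropic circles, whose symplectic normal bundles are framed by the coordinates $z$. Attach to $D_1^*L$, along these framed circles, the product of $T^*S^1$ with a Weinstein $1$-handle \cite{Wei91}. After perturbation this amounts to attaching one handle of index $1$ and one of index $2$. By the isotropic neighbourhood theorem, if the handle is thin then the result embeds symplectically in $T^*L$ with $\Gamma$ as the core.

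We obtain a Weinstein domain $(M_0,\lambda)$ which is a neighbourhood of $D_1^*L\cup\Gamma$ in $T^*L$. The form $\lambda$ is the canonical one on $D_1^*L$, and we may assume that $M_0\setminus D_2^*L$ lies within distance $1/4$ of $\Gamma$. Let $M$ be the completion of $M_0$. It is homotopy equivalent to $L\vee S^1\vee S^2$.

Over the part $\{|s|\le1/2\}$ of the chart, $M_0$ is the disjoint union of a subset of $D_2^*L$ and a subset on which $|z|\le1/4$ and $\sigma\ge15/4$. We call the latter the \textbf{band}.

Let $\hM_0\to M_0$ be the infinite cyclic cover made from copies of the complement of the band, indexed by $i\in\Z$. The $i$th band joins the side $s=-1/2$ of the $i$th copy to the side $s=1/2$ of the $(i+1)$st. We write $\hL_i$ for the zero section in the $i$th copy, and $\hM\to M$ for the corresponding cover of $M$.

\subsection{The finger}

We first move $L$ so that it has two parallel sheets. Choose $\delta>0$ such that $M_0$ contains all points with $p_\theta=0$, $|z|\le2\delta$, $|p_z|\le\delta$ and $(s,\sigma)$ within $\delta$ of $\gamma\cup[-2,2]\times\{0\}$.

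In the $(s,\sigma)$-plane, push a thin finger out of the $s$-axis at $s=-1$ and along $\gamma$. Stop when its tip is a segment $J\times\{\epsilon_0\}$, where $J$ is a small open interval centred at $1$ and $\epsilon_0>0$ is as small as we wish. At the same time, lower the axis slightly near $s=-3/2$ so that the signed area swept out is zero. This gives embedded curves $c_t$, $t\in[0,1]$, and compactly supported functions $k_t$ on them with $dk_t=(d\sigma\wedge ds)(\partial_tc_t,\cdot)$. The size of $k_t$ is bounded by a constant times the width of the finger.

Let $\kappa(z)$ be a cutoff function equal to $1$ for $|z|\le\delta$ and supported in $|z|<2\delta$. The equations
\[
p_\theta=0,\qquad (s,\sigma)\in c_{t\kappa(z)},\qquad p_z=t\,k_{t\kappa(z)}\,d\kappa
\]
define an exact Lagrangian isotopy of $L$, which stays in $M_0$ if the finger is thin. It drags the circle $\{z=0,\ s=-1\}$ along $\Gamma$. Set
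\[
U=S^1\times\{|z|<\delta\}\times J.
\]
The final Lagrangian meets $D_1^*U$ in two sheets: the zero section, and the graph of $\epsilon_0\,ds$, which we call the \textbf{tip}.

\subsection{The Lagrangians $L(h)$}

Let $J_0\subset J$ be a closed interval centred at $1$, and set
\[
\T=S^1\times\{|z|\le\delta/2\}\times J_0.
\]
Choose a compactly supported function $\phi$ on $U$ such that $\phi=s-1$ on $\T$ and $\partial_s\phi<1$ outside $\T$. A product of a function of $z$ and a function of $s$ will do. We take $\epsilon_0$ so small that $\epsilon_0(1+\sup|d\phi|)<1/2$.

Let $Y\cong S^1\times D^{n-2}$ be a tubular neighbourhood of a circle in $S^1\times\{|z|<\delta/2\}$ which winds \emph{twice} around the first factor. The reason for this choice is that every vector bundle over $U$ is trivial over $Y\times J_0$.

Let $\mathcal{H}$ be the set of admissible functions supported in the interior of $Y\times J_0$, with $s$ in the role of $\xi$. For $h\in\mathcal{H}$ we compute $\Theta(h)\in\A$ using the map $\theta:Y\to S^1$. Since $\dim Y\ge6$, Theorem \ref{THM: HW} shows that $\Theta(\mathcal{H})$ is the infinite subgroup generated by the $a_{2k}$.

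For $h\in\mathcal{H}$ and $0\le\epsilon\le\epsilon_0$, define a function on $U$ by
\begin{equation}\label{EQ: psi}
\psi_{\epsilon,h}=\epsilon_0(s-1-\phi)+\epsilon(\phi+h).
\end{equation}
It equals $\epsilon_0(s-1)$ outside a compact set and equals $\epsilon(s-1+h)$ on $\T$. Outside $\T$ its $s$-derivative is positive. Hence it has no critical points for $\epsilon>0$, while for $\epsilon=0$ its critical set is $\T$.

\begin{defn}
Suppose that $\epsilon$ is small enough for the graph of $d\psi_{\epsilon,h}$ to lie in $D_1^*U$. Then $L(h,\epsilon)$ is the exact Lagrangian obtained by replacing the tip by this graph.
\end{defn}

For $\epsilon>0$ this Lagrangian is embedded, and its Hamiltonian isotopy class does not depend on $\epsilon$. We denote it by $L(h)$. The Lagrangian $L(0)$ is Hamiltonian isotopic to $L$. For $\epsilon=0$ we obtain an immersed Lagrangian $L_*$, independent of $h$, whose two sheets touch along $\T$.

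\subsection{The main theorem}

\begin{thm}\label{THM: main}
Let $L$ be a closed connected manifold of dimension $n\ge7$, and let $M$ be the Weinstein manifold of Section \ref{SUBSEC: M}.
\begin{enumerate}
\item\label{PART: flexible}
\begin{enumerate}
\item For every $h\in\mathcal{H}$, there is an exact Lagrangian concordance between $L$ and $L(h)$.
\item For every $h\in\mathcal{H}$, the Legendrian lifts of $L$ and $L(h)$ are Legendrian isotopic.
\item There is a subset $\mathcal{H}_0\subset\mathcal{H}$ with $\Theta(\mathcal{H}_0)$ infinite such that $L(h)$ is smoothly isotopic to $L$ for all $h\in\mathcal{H}_0$.
\end{enumerate}
\item\label{PART: rigid} Suppose that $\chi(L)$ is even. If $L(h)$ and $L(h')$ are Hamiltonian isotopic in $M$, then $\Theta(h)=\Theta(h')$.
\end{enumerate}
In particular, if $\chi(L)$ is even, then $M$ contains infinitely many exact Lagrangian copies of $L$ which are pairwise concordant, Legendrian isotopic and smoothly isotopic, but pairwise not Hamiltonian isotopic.
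\end{thm}

\begin{cor}
For every $n\ge7$ there is a Weinstein manifold of dimension $2n$ containing infinitely many Lagrangian spheres which are isomorphic in the derived Fukaya category, no two of which are Lagrangian isotopic. Any two are the ends of an exact cobordism diffeomorphic to $\R\times S^n$ which is not Hamiltonian isotopic to a suspension.
\end{cor}

\begin{proof}
Take $L=S^n$. Every Lagrangian isotopy of a sphere of dimension at least two is Hamiltonian, and the ends of an exact concordance of spheres are isomorphic by \cite{BC14}.
\end{proof}

\section{Proof of the main theorem}\label{SEC: proof}

\subsection{Concordances and isotopies}

\begin{proof}[Proof of Theorem \ref{THM: main}, part \eqref{PART: flexible}]
A path in $\mathcal{H}$ gives a Hamiltonian isotopy, so we are free to rescale $h$ about $s=1$ as in \eqref{EQ: rescale}. Choose a function $\rho$, compactly supported in the interior of $\T$, which equals $1$ near the supports of all the rescalings. Choose $\nu_0>0$ with $\nu_0\sup|\partial_s\rho|<1$. After rescaling we may assume that $|h|<\nu_0/3$, and that $|s-1|<\nu_0/3$ on the support of $h$.

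(a) Choose $\mu:\R\to[0,1]$ with $\mu(\tau)=0$ for $\tau\le0$ and $\mu(\tau)=1$ for $\tau\ge1$. Choose also a compactly supported $\nu:\R\to[0,\nu_0]$ with $\nu'>|\mu'|\sup|h|$ on $[0,1]$. This is possible if $|\mu'|\le2$. We claim that
\[
\Psi=\psi_{\epsilon,0}+\epsilon\big(\mu(\tau)h+\nu(\tau)\rho\big)
\]
has no critical points on $\R\times U$. Away from the support of $h$ we have $\partial_s\Psi>0$. Near the support of $h$ we have $\rho=1$. There $\partial_\tau\Psi>0$ for $\tau\in[0,1]$, while for other values of $\tau$ the function is $\epsilon s$ or $\epsilon(s+h)$ plus a function of $\tau$. This proves the claim.

In the product $\R\times L(0,\epsilon)$, replace $\R$ times the tip by the graph of $d\Psi$. For small $\epsilon$ this graph lies in $T^*\R\times D_1^*U$. The only other sheet in that region is the zero section, which the graph avoids. The result is an embedded concordance from $L(0,\epsilon)$ to $L(h,\epsilon)$.

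(b) The functions $\nu\rho$ and $h+\nu\rho$ are admissible for $0\le\nu\le\nu_0$. So it suffices to treat the family of immersions with tips given by $\psi_{\epsilon,0}+\epsilon(th+\nu_0\rho)$, $t\in[0,1]$. Their double points lie in the support of $h$. There the primitives of $\lambda$ on the two sheets differ by
\[
C+\epsilon(s-1+th+\nu_0),
\]
where the constant $C$ is independent of $\epsilon$ and $t$. The term in parentheses is positive and bounded, so the difference is non-zero for small $\epsilon>0$. The Legendrian lifts are therefore embedded.

(c) Consider the homotopy class, relative to the boundary, of the map $d(s+h):Y\times J_0\to\R^n\setminus\{0\}$. It is additive under stacking, and so defines a homomorphism
\[
\pi_0\mathcal{E}(Y)\to\pi_{n-1}(S^{n-1})\oplus\pi_n(S^{n-1})=\Z\oplus\Z_2.
\]
Let $\mathcal{H}_0$ consist of those $h$ whose class lies in the kernel. The quotient $\Theta(\mathcal{H})/\Theta(\mathcal{H}_0)$ is finitely generated and annihilated by $2$. It is thus finite, and $\Theta(\mathcal{H}_0)$ is infinite. For $h\in\mathcal{H}_0$, the form $d(s+h)$ is joined to $ds$ through nowhere vanishing $1$-forms. The graphs of $\epsilon$ times these forms give the smooth isotopy.
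\end{proof}

The rest of this section proves part \eqref{PART: rigid}. We assume that $\chi(L)$ is even and that $L(h)$ is Hamiltonian isotopic to $L(h')$.

\subsection{A loop of pairs of Lagrangians}

The assumption gives a smooth loop of exact immersed Lagrangians in $M$,
\[
L\leadsto L(0,\epsilon_0)\leadsto L_*\leadsto L(h,\epsilon)\leadsto L(h',\epsilon)\leadsto L_*\leadsto L(0,\epsilon_0)\leadsto L,
\]
parametrized by $t\in[0,1]$. The first and last steps are the finger move, the middle step is the given isotopy, and in the other four steps only the parameter $\epsilon$ varies. The Lagrangians are embedded except at the two times $t_1<t_2$ when the loop passes through $L_*$.

For $i=0,1$, let $A^i_t\subset\hM$ be the lift starting at $\hL_i$. The classes of the $\hL_k$ in $H_n(\hM;\Z_2)$ are distinct, so $A^i_1=\hL_i$ and $A^i_{t_1}=A^i_{t_2}$. Each $A^i_t$ is embedded for all $t$, because the tip of $L_*$ lies in a different copy of $D_1^*L$ from the sheet that it touches. Hence $A^i_t$ is generated by a compactly supported Hamiltonian $H^i_t$ on $\hM$.

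The Lagrangians $A^0_t$ and $A^1_t$ are disjoint for $t\ne t_1,t_2$. At these two times they meet along the copy of $\T$ in $\hL_1$. Near that set, and for nearby $t$, the Lagrangian $A^1_t$ is the zero section and $A^0_t$ is the graph of $d\psi_t$, where $\psi_t$ is of the form \eqref{EQ: psi}.

We now apply the Liouville flow for time $-T$ to the whole picture. This preserves the $\hL_i$, multiplies $\psi_t$ and $\sup|H^i_t|$ by $e^{-T}$, and for large $T$ moves the supports of the $H^i_t$ into the interior of $\hM_0$. We keep the same notation. The value of $T$ is fixed below, after some choices which do not depend on it.

\subsection{Embedding in a cotangent bundle}

Choose a function $\upsilon:[-1/2,1/2]\to[0,1]$ which is non-decreasing, equal to $0$ near $-1/2$ and equal to $1$ near $1/2$. Define $u:\hM_0\to\R$ to be $i$ on the $i$th copy of the complement of the band, and $i+\upsilon(s)$ on the $i$th band. Choose a function $a(s)\ge0$ which is supported where $|\upsilon-1/2|<1/4$ and is positive where $\upsilon=1/2$. Define $\beta:\hM_0\to\R^3\setminus\{0\}$ by
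\[
\beta=\begin{cases}(a\cos\theta,\ a\sin\theta,\ u-1/2)&\text{on the $0$th band},\\ (0,\ 0,\ u-1/2)&\text{elsewhere}.\end{cases}
\]
Then $\beta$ is constant on $\hL_i$, with value $b_i=(0,0,i-1/2)$. It maps the lift of $\Gamma$ from $\hL_0$ to $\hL_1$ onto a sphere which winds once around the origin.

Let $m\in\hM_0$ have image $(q,p)\in T^*L$. Locally $\beta$ is a function of $q$ alone, so for $w=(x,y)\in T^*\R^3$ we can set
\[
j(m,w)=\big(q,\ p-\langle y,d\beta\rangle;\ x+\beta(m),\ y\big)\in T^*L\times T^*\R^3.
\]
This is locally the cotangent lift of $(q,x)\mapsto(q,x+\beta(q))$, and so it is symplectic. We say that two points of $T^*L\times T^*\R^3$ form a \textbf{coincidence} if all their coordinates agree, except possibly $p$. Set
\[
\mathcal{N}=S^1\times D^{n-2}(1)\times[-1,1]\subset L.
\]

\begin{lem}\label{LEM: j}
There is $r_*>0$ with the following property. If $|w|,|w'|\le r_*$ and $j(m,w)$, $j(m',w')$ form a coincidence, then one of the following holds:
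\begin{enumerate}
\item $u(m)=u(m')$ and $w=w'$.
\item The common base point $q$ lies in $\mathcal{N}$, and the $\sigma$-coordinates of $j(m,w)$ and $j(m',w')$ are different.
\end{enumerate}
Moreover, $j$ is injective on $\hM_0\times\{|w|\le r_*\}$.
\end{lem}

\begin{proof}
Take $r_*<1/2$, so that $|u(m)-u(m')|<1$. Suppose that both or neither of $m$ and $m'$ lie in a band. Since they have the same base point, $u(m)-u(m')$ is an integer and hence zero. The two points then lie in the same band or in the same copy of its complement. Thus $\beta(m)=\beta(m')$ and $w=w'$. If their images also have the same $p$-coordinate, then $m=m'$.

If exactly one of them lies in a band, then $q\in\mathcal{N}$ and the $\sigma$-coordinates of $m$ and $m'$ differ by at least $7/4$. The correction $\langle y,d\beta\rangle$ is $O(r_*)$, uniformly on $\hM_0$. This gives (2) for small $r_*$.
\end{proof}

We also take $r_*<\inf|\beta|$, so that the image of $j$ lies over $\R^3\setminus\{0\}$.

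For $i=0,1$, let $U_i$ be the ball of radius $1/8$ about $b_i$. Near $U_i$ the image of $\beta$ lies in the third coordinate axis. Apply Lemma \ref{LEM: saucer} to this axis to obtain a function $F_i$ and a sphere $\Lambda_i$ over $U_i$. After decreasing $r_*$, the sphere $\Lambda_i$ contains the disc $D_i$ of radius $r_*$ in $(b_i,0)+\ell_i$. Choose $r<r_*$ such that the rest of $\Lambda_i$ stays at distance greater than $r$ from $\beta(\hM_0)\times\{0\}$.

Set $K^i_0=L\times\Lambda_i$, where $L$ denotes the zero section. Its part $L\times D_i$ is the image under $j$ of $\hL_i\times\{w\in\ell_i:|w|\le r_*\}$.

Let $\zeta$ be a cutoff function equal to $1$ near $0$ and vanishing on $[r^2/2,\infty)$. Using $j$, we regard $\zeta(|w|^2)H^i_t(m)$ as a compactly supported Hamiltonian on $T^*L\times T^*\R^3$. Let $K^i_t$ be the image of $K^i_0$ under its flow. This flow preserves $|w|$, and multiplies $w$ by a complex number $e^{\sqrt{-1}\alpha}$ with
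\[
|\alpha|\le2\sup|\zeta'|\cdot\sup|H^i|.
\]
\emph{We fix $T$ so large that $|\alpha|<\pi/4$.} Near $w=0$ the flow is that of $H^i_t$, so there $K^i_t$ is $j(A^i_t\times\ell_i)$.

\begin{lem}\label{LEM: coincidences}\leavevmode
\begin{enumerate}
\item For all $t$, we have $K^0_t\cap K^1_t=j\big((A^0_t\cap A^1_t)\times\{0\}\big)$.
\item If a point of $K^0_1$ and a point of $K^1_1$ form a coincidence, then their base point lies in $\mathcal{N}$ and their $\sigma$-coordinates are different.
\end{enumerate}
\end{lem}

\begin{proof}
The part $L\times(\Lambda_i\setminus D_i)$ does not move, and it takes part in no coincidence. Indeed, the $T^*\R^3$-coordinate of a point of $K^{1-i}_t$ lies either in $\Lambda_{1-i}$ or within $r$ of $\beta(\hM_0)\times\{0\}$.

So consider a coincidence between $j(m,w)\in K^0_t$ and $j(m',w')\in K^1_t$. The vectors $w$ and $w'$ lie in rotations of $\ell_0$ and $\ell_1$ by angles less than $\pi/4$. Since $\ell_1$ is the rotation of $\ell_0$ by $\pi/2$, the equality $w=w'$ forces $w=0$. In that case $m\in A^0_t$ and $m'\in A^1_t$. Together with the injectivity of $j$, this proves (1).

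If $t=1$ and $w=w'$, then $m\in\hL_0$ and $m'\in\hL_1$, so $u(m)\ne u(m')$. Thus the first case of Lemma \ref{LEM: j} cannot occur, which proves (2).
\end{proof}

\subsection{The difference function}

All of these Lagrangians and Hamiltonians live over a compact spherical shell in $\R^3\setminus\{0\}$. Embed this shell in $B=S^2\times S^1$ in the standard way, and let $\widetilde B=S^3\times S^1\to B$ be the Hopf bundle. Trivializing the bundle over $U_i$ and extending by $\xi$, we view $F_i$ as a tame function on $L\times\widetilde B\times\R$. It generates $K^i_0\subset T^*(L\times B)$. Proposition \ref{PROP: lifting} gives functions
\[
S^i_t:L\times\widetilde B\times\R^{N_i}\to\R,\qquad S^i_0=F_i\oplus Q_i,
\]
which generate $K^i_t$.

Set
\[
V'=(\widetilde B\times_B\widetilde B)\times\R^{N_0}\times\R^{N_1},\qquad V=L\times V',
\]
with points written $(q,e_0,e_1,v_0,v_1)$. Define $c:V\to S^1$ by $e_0=c\cdot e_1$.

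Choose a closed ball in $\R^{N_i}$ outside which $S^i_t=S^i_0$ and $|\partial_{v_i}S^i_0|\ge1$. Let $\kappa_i$ be a compactly supported function equal to $1$ near this ball, with $|d\kappa_i|\cdot\sup|S^{1-i}_t-S^{1-i}_0|<1$. The \textbf{difference function} $\Delta_t:V\to\R$ is
\[
\Delta_t=S^0_0-S^1_0+\kappa_1(v_1)(S^0_t-S^0_0)-\kappa_0(v_0)(S^1_t-S^1_0).
\]
It equals $\Delta_0$ outside a fixed compact set. If $v_i$ lies outside its ball, then $\partial_{v_i}\Delta_t\ne0$. Near the remaining points, $\Delta_t=S^0_t-S^1_t$.

It follows that the critical points of the restriction of $\Delta_t$ to $\{q\}\times V'$ correspond to the coincidences between $K^0_t$ and $K^1_t$ over $q$. At such a point, the derivative of $\Delta_t$ along $L$ is the difference of the two $p$-coordinates. By Lemma \ref{LEM: coincidences}(1), $\Delta_t$ has no critical points for $t\ne t_1,t_2$.

The function $\Delta_0$ does not depend on $q$, and it is regular. Indeed, let $\mu$ be a function on $B$ equal to $0$ on $U_0$ and to $1$ on $U_1$, and let $\xi_i$ be the first coordinate of $v_i$. Then $\mu\,\partial_{\xi_0}-(1-\mu)\,\partial_{\xi_1}$ is a complete vector field along which $\Delta_0$ has derivative $1$. Its flow identifies $V$ with $L\times Z\times\R$ and $\Delta_0$ with $\xi$. We can therefore define
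\[
\Theta_t=\Theta(\Delta_t,\Delta_0)\in\A,\qquad t\ne t_1,t_2.
\]
This is locally constant in $t$, and $\Theta_0=0$.

\begin{prop}\label{PROP: end}
$\Theta_1=0$.
\end{prop}

\begin{proof}
Choose a Morse function $f$ on $L$ which equals the coordinate $z_1$ near $\mathcal{N}$. Its critical points lie in $\Omega=L\setminus\mathcal{N}$, which is connected. By Lemma \ref{LEM: coincidences}(2), the restriction of $\Delta_1$ to $\{q\}\times V'$ has no critical points for $q\in\Omega$. At a critical point of this restriction with $q\in\mathcal{N}$, the same lemma gives
\[
\partial_s(\Delta_1+Rf)=\partial_s\Delta_1\ne0.
\]
So Proposition \ref{PROP: index} applies to $\Delta_1-\Delta_0$. It shows that $\Theta_1\in\chi(L)\,\A=0$.
\end{proof}

\subsection{The jumps at $t_1$ and $t_2$}

Let $t$ be close to $t_1$ or $t_2$, and let $q\in U$. The points
\[
(q,d\psi_t;\,b_1,0)\in K^0_t\qquad\text{and}\qquad(q,0;\,b_1,0)\in K^1_t
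\]
form a coincidence. Near these points, $K^0_t$ and $K^1_t$ are the graphs of the differentials of $\psi_t(q)+|x-b_1|^2/2$ and $-|x-b_1|^2/2$. The coincidence therefore gives a \emph{non-degenerate} critical point $v_t(q)$ of the restriction of $\Delta_t$ to $\{q\}\times V'$. It depends smoothly on $(t,q)$, and its critical value is $\psi_t(q)+C_t$ for a constant $C_t$. For $k=1,2$, the critical set of $\Delta_{t_k}$ is $v_{t_k}(\T)$.

The next lemma is where $\pi_2(M)$ enters.

\begin{lem}\label{LEM: degree}
The maps $c\circ v_{t_1}$ and $c\circ v_{t_2}$ from $U\simeq S^1$ to $S^1$ have the same degree, which is $\pm1$.
\end{lem}

\begin{proof}
The function $S^i_t$ determines a section of the circle bundle over $K^i_t$. Restricting to $j(A^i_t\times\{0\})$ gives a section $e_i$ of $\beta^*\widetilde B$ over $A^i_t$. Along $\T$, the map $c\circ v_{t_k}$ is the ratio $e_0/e_1$.

Consider the circle $\{z=0,\ s=1\}\subset\T$. It is null-homotopic in $A^0_{t_k}$ and in $A^1_{t_k}$: we take discs in $\hL_0$ and $\hL_1$ bounding the circles at $s=-1$ and $s=1$ respectively, and transport them by the finger moves. The two discs form a sphere in $\hM_0$, which can be taken to be the same for $k=1$ and $k=2$. The section $e_0$ extends over one hemisphere and $e_1$ over the other. So the degree of $e_0/e_1$ is the Euler number of $\beta^*\widetilde B$ on this sphere, with a fixed sign convention.

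The sphere is homotopic to the union of the original discs with the lift of $\Gamma$ from $\hL_0$ to $\hL_1$. The map $\beta$ sends this once around the origin, so the Euler number is $\pm1$.
\end{proof}

Replacing $c$ by its inverse if necessary, we may assume that both maps are homotopic to $\theta$. This does not affect Proposition \ref{PROP: end}.

\begin{prop}\label{PROP: jumps}
As $t$ passes $t_1$, the class $\Theta_t$ changes by $\Theta(h)$. As $t$ passes $t_2$, it changes by $\Theta(h')$.
\end{prop}

\begin{proof}
The two cases are the same up to reversing time, so we treat $t_1$. We apply the parametrized Morse lemma to the critical points $v_t(q)$. It gives Euclidean vector bundles $V_\pm$ over a neighbourhood of $\T$ in $U$, and a smooth family of embeddings into $V$ of a small disc bundle in $V_+\oplus V_-$, in which
\begin{equation}\label{EQ: normal form}
\Delta_t=\psi_t(q)+C_t+Q(\eta),\qquad Q(\eta)=|\eta_+|^2-|\eta_-|^2.
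\end{equation}
Compose $\Delta_t$ with a compactly supported isotopy of $V$ which is the identity at $t_1$, and shrink the neighbourhood. In this way we may assume that the embedding does not depend on $t$. By homotopy invariance this does not change $\Theta_t$. The bundles $V_\pm$ are trivial over $Y\times J_0$ by the choice of $Y$.

For small $\epsilon>0$ there are times $t_-<t_1<t_+$, tending to $t_1$ as $\epsilon\to0$, such that
\[
\psi_{t_-}=\epsilon(s-1)\ \text{ on }\T,\qquad \psi_{t_+}=\psi_{t_-}+\epsilon h.
\]
Here we have absorbed the factor $e^{-T}$ into $\epsilon$. Fix a cutoff function $\kappa(\eta)$, depending only on $|\eta|$, which is supported in the disc bundle and equal to $1$ near $\eta=0$. Set
\[
\Delta'=\Delta_{t_-}+\epsilon\kappa h.
\]
For small $\epsilon$, Lemma \ref{LEM: local} applies to $\Delta_{t_-}/\epsilon$, with quadratic form $Q/\epsilon$. Together with Lemma \ref{LEM: degree}, it shows that $\Delta'$ has no critical points and that
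\[
\Theta(\Delta',\Delta_{t_-})=\Theta(h).
\]

It remains to compare $\Delta'$ with $\Delta_{t_+}$. Let $\mathcal{O}$ be a fixed neighbourhood of $v_{t_1}(\T)$ on which \eqref{EQ: normal form} holds and $\kappa=1$. On $\mathcal{O}$ the two functions differ by a constant. Outside $\mathcal{O}$ the function $\Delta_{t_1}$ has no critical points. Both functions agree with $\Delta_{t_1}$ outside a fixed compact set and converge to it in $C^1$ as $\epsilon\to0$. So for small $\epsilon$, the linear interpolation between $\Delta'$ and $\Delta_{t_+}$ has no critical points. By \eqref{EQ: cocycle},
\[
\Theta_{t_+}-\Theta_{t_-}=\Theta(\Delta_{t_+},\Delta_{t_-})=\Theta(\Delta',\Delta_{t_-})=\Theta(h).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM: main}, part \eqref{PART: rigid}]
Propositions \ref{PROP: end} and \ref{PROP: jumps} give
\[
0=\Theta_1=\Theta(h)+\Theta(h').
\]
Since $2\A=0$, we conclude that $\Theta(h)=\Theta(h')$.
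\end{proof}

\section{Further directions: Self-linking and duality}

Nothing in this section is used above, and we do not prove the statements proposed in it.

Although our Lagrangians can be spheres, the manifold $M$ is not simply connected. The cyclic cover is what allowed us to replace one Lagrangian by two disjoint ones. Without it, one has to compare a Lagrangian with itself, and the difference function then has a critical submanifold diffeomorphic to $L$. Each double point would contribute twice, once for each ordering of its sheets. The two contributions should be exchanged by the Poincar\'e duality of Floer complexes studied in \cite{Cam19}. On $\A$ the corresponding involution should be $a_k\mapsto a_{-k}$, and the sums $a_k+a_{-k}$ still generate an infinite group. This suggests the following.

\begin{conj}
For $n\ge7$, the simply connected Weinstein manifold obtained from $T^*S^n$ by attaching one $2$-handle contains infinitely many concordant Lagrangian spheres which are pairwise not Hamiltonian isotopic.
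\end{conj}

Two other cases remain open. When $\chi(L)$ is odd, Proposition \ref{PROP: index} gives no constraint, and we do not know whether the Lagrangians $L(h)$ are knotted. The bound $n\ge7$ is needed for the realization of pseudo-isotopies in Theorem \ref{THM: HW}(3), and our method says nothing about Lagrangian surfaces. It would be interesting to know whether concordance implies Hamiltonian isotopy for exact Lagrangians in symplectic $4$-manifolds.

\end{document}
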